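\documentclass{amsart}
\usepackage{amssymb}

\newfont{\cyr}{wncyr10}
\newcommand{\Sha}{\mbox{\cyr Sh}}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\co}{\mathcal O}
\newcommand{\sel}{\mathcal F}
\newcommand{\cz}{\mathcal Z}
\newcommand{\cp}{\mathcal P}
\newcommand{\cn}{\mathcal N}
\newcommand{\gm}{\mathfrak m}
\newcommand{\ga}{\mathfrak a}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\leg}[2]{\Big(\frac{#1}{#2}\Big)}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{BigThm}{Theorem}
\renewcommand{\theBigThm}{\Alph{BigThm}}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title[Quadratic twists of rank two]
{Quadratic twists of rank two of elliptic curves without rational $2$-torsion}
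\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G05, 11N32, 11N36}

\begin{document}

\begin{abstract}
Gouv\^ea and Mazur constructed, for an elliptic curve over $\Q$, many
quadratic twists with root number $+1$ and a point of infinite order.
We show that if the curve has no rational point of order two, then
infinitely many of these twists have $2$-Selmer rank exactly two.
By the recently announced finiteness of Tate--Shafarevich groups,
every such curve therefore has infinitely many quadratic twists of
Mordell--Weil rank exactly two.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$, given by $y^2=f(x)$ with
$f\in\Z[x]$ a monic cubic, and let $E^D$ be the quadratic twist
$Dy^2=f(x)$. We assume throughout that
$$E(\Q)[2]=0,$$
or equivalently that $f$ is irreducible. This holds for almost all
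elliptic curves ordered by height. The $2$-Selmer group of a twist
sits in the exact sequence
$$0\to E^D(\Q)/2E^D(\Q)\to \Sel_2(E^D)\to \Sha(E^D)[2]\to 0.$$

It is expected that infinitely many twists of $E$ have rank exactly
two. To prove this one must construct points and bound Selmer groups
for the same values of $D$. The twists of rank at least two have
density zero by the work of Smith \cite{smith}, so theorems about a
positive proportion of twists do not apply to them directly.
Our main result, proved in Section \ref{sieve section}, is the following.

\begin{BigThm}\label{A}
Let $\Sigma$ be a finite set of primes and let $\delta>0$. For all
large $H$ there are at least $H^{1/2-\delta}$ squarefree integers $D$
with $|D|\le H$ such that
\begin{enumerate}
\item $D$ is a square in $\Q_q$ for every $q\in\Sigma$,
\item $E^D(\Q)$ contains a point of infinite order,
\item $\Sel_2(E^D)\cong(\Z/2\Z)^2$ and
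$\Sel_{2^\infty}(E^D)\cong(\Q_2/\Z_2)^2$.
\end{enumerate}
\end{BigThm}

For such a $D$, either $E^D$ has rank two, or it has rank one and
$\Sha(E^D)[2^\infty]$ is infinite. The finiteness of Tate--Shafarevich
groups over number fields has recently been announced by OpenAI
\cite{openai}. We take this statement from \cite[\S1]{gehrunger},
where it is quoted and applied, and have not checked its proof. We need
only that $\Sha(E')[2^\infty]$ is finite for elliptic curves $E'/\Q$.
This is used to deduce the next theorem from Theorem \ref{A}, and
nowhere else.

\begin{BigThm}\label{B}
For the integers $D$ of Theorem \ref{A}, the group $E^D(\Q)$ has rank
two and $\Sha(E^D)[2^\infty]=0$. In particular, every elliptic curve
over $\Q$ without a rational point of order two has infinitely many
quadratic twists of rank exactly two.
\end{BigThm}

We compare these statements with earlier work. Put $F(x,z)=z^3f(x/z)$.
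The twist by $D=zF(x,z)$ has an obvious rational point, and Gouv\^ea
and Mazur \cite{gouvea-mazur} used this to find $H^{1/2-\delta}$ twists
whose rank, under the parity conjecture, is even and at least two.
Stewart and Top \cite{stewart-top} sharpened the count and obtained
unconditional results with smaller exponents. These arguments do not
determine the rank. Theorem \ref{A} supplies the missing upper bound
with no loss in the exponent of Gouv\^ea and Mazur.

The existence of infinitely many elliptic curves over $\Q$ of rank
exactly two was proved by Zywina \cite{zywina}, and earlier, under the
parity conjecture, by Byeon and Jeong \cite{byeon-jeong}. Koymans and
Pagano \cite{koymans-pagano} construct twists of rank one over every
number field. In these papers the curves have rational $2$-torsion,
and the descent is controlled by making all the varying factors of the
discriminant prime. For our curves that approach would require $z$ and
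$F(x,z)$ to be prime simultaneously. Achenjang and Woo
\cite{achenjang-woo} have proved such a result for a quadratic form in
place of $F$, but as far as we know the cubic case is open, and
Theorem \ref{A} was not known for any curve with $E(\Q)[2]=0$.
We do not treat curves with rational $2$-torsion here.

Our proof makes $F(x,z)$ prime, by the theorem of Heath-Brown and Moroz
\cite{heath-brown,hbm}, and allows $z$ to have many prime factors.
Changing the local condition at the prime $|F(x,z)|$, in the manner of
Mazur and Rubin \cite{mazur-rubin}, we obtain a Selmer group which
depends only on $z$ and the symbols $(\frac xq)$ for $q\mid z$. It
suffices that this group have dimension one. From Smith's theorem we
deduce that, at suitable scales, this fails for less than $16.5$ percent
of the pairs $(x,z)$. A sieve in the variable $x$ then shows that the bad
pairs account for at most about six times their expected share of the
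prime values of $F$. As $6\times0.165<1$, some prime values are left
over. The step from Smith's theorem to our groups rests on the
Markov model of \cite{kmr-markov}, and the remainder terms of the sieve
are estimated by a variant of the method of Burgess \cite{burgess}.

\bigskip

We fix some notation. The letters $q,\ell,m$ denote primes, $v$ a place
of $\Q$, and $\omega(n)$ the number of primes dividing $n$. Dimensions
are over $\Z/2\Z$, and $\N$ is the absolute norm. Let $L$ be the cubic
field generated by a root of $f$. We speak of the \emph{cyclic case}
if $L/\Q$ is Galois, and of the \emph{noncyclic case} otherwise. Let
$\chi$ be the Dirichlet character attached to
$\Q(\sqrt{\mathrm{disc}(L)})$, which is trivial exactly in the cyclic
case. Set
$$\tau=(-1)^{\dim\Sel_2(E)},\qquad
\tau'=\begin{cases}\ \ \tau&\text{in the noncyclic case,}\\
-\tau&\text{in the cyclic case.}\end{cases}$$
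Implied constants may depend on $E$, $\Sigma$, and the choices made in
Section \ref{choices}.


\section{Cubic forms and rational points}

In this section we choose an equation for $E$ and congruence conditions
on $(x,z)$, and state the theorem of Heath-Brown and Moroz.

\subsection{Admissible pairs}\label{choices}

Start from any equation $y^2=f_0(x)$ for $E$ with $f_0\in\Z[x]$ a monic
cubic. Let $u$ be a positive perfect square divisible by
$24\,\mathrm{disc}(f_0)$ and by the primes of $\Sigma$, and put
$$f(x)=u^3f_0\big((x-r)/u\big)$$
for some $r\in\Z$. Then $y^2=f(x)$ is again an equation for $E$. Every
prime dividing $\mathrm{disc}(f)$ divides $u$, and every root of $f$ in
$L$ is congruent to $r$ modulo $u\co_L$. The conductor of $\chi$ divides
$u$, and in the cyclic case so does the conductor of $L$.

Taking $u$ large, we may choose $r$ so that $\tau f(1)>0$, and so that in
the cyclic case $1$ lies between two consecutive real roots of $f$.
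Indeed, in that case $f$ has three real roots, and it takes opposite signs
on the two bounded intervals between them. Let $J$ be the connected
component of $\{\tau f>0\}\subset\R$ which contains $1$.

Choose an integer $c$ prime to $u$, with $\chi(\tau c)=-1$ in the
noncyclic case. Let $M$ be the product of $u$ with all primes
$q\le10^4$ not dividing $u$. Choose integers $x_0,z_0$ with
$$z_0\equiv c,\qquad x_0\equiv(r+1)c\pmod u,$$
and with $z_0\equiv1$ and $f(x_0)\not\equiv0$ modulo each of the other
primes dividing $M$. This is possible because those primes are at least
$5$. The integer $D_0=z_0F(x_0,z_0)$ is prime to $M$. Since $8\mid M$, a
unit modulo $M$ is a square modulo $M$ if and only if it is a square in
$\Q_q$ for all $q\mid M$. The same holds with $u$ in place of $M$.

\begin{Def}
A residue class of pairs modulo $M$ is \emph{admissible} if it is the
class of $(t^2x_0,t^2z_0)$ for some $t$ prime to $M$. A pair $(x,z)$ of
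positive integers is \emph{admissible} if its class is admissible and
$x/z\in J$.
\end{Def}

\begin{Lem}\label{admissible}
Let $(x,z)$ be admissible, and put $D=zF(x,z)$.
\begin{enumerate}
\item $D$ is prime to $M$ and has sign $\tau$. The quotient $D/D_0$ is a
square in $\Q_q$ for $q\mid M$, and $D_0$ is a square in $\Q_q$ for
$q\mid u$.
\item If $\theta'\in L$ is a root of $f$, then $F(x,z)(x-\theta'z)$ is a
square in $L\otimes\Q_q$ for $q\mid u$.
\item In the noncyclic case $\chi(|F(x,z)|)=-1$.
\end{enumerate}
\end{Lem}
\begin{proof}
We have $D\equiv t^8D_0\pmod M$ and $|F(x,z)|=\tau F(x,z)$. Modulo
$u\co_L$ we have
$$z\equiv x-\theta'z\equiv t^2c,\qquad F(x,z)\equiv(t^2c)^3,
\qquad D_0\equiv c^4.$$
All the claims follow from these congruences and Hensel's lemma.
\end{proof}

For $D=zF(x,z)$, the curve $E^D$ has the rational point
$$P_{x,z}=(x/z,\ 1/z^2).$$

\subsection{Prime values}

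For squarefree $n$, let $\rho(n)$ be the number of roots of $f$ modulo
$n$. By the prime ideal theorem the product
$$\sigma_1=\prod_{q\mid M}\Big(1-\frac1q\Big)^{-1}
\prod_{q\nmid M}\Big(1-\frac{\rho(q)}q\Big)\Big(1-\frac1q\Big)^{-1},$$
taken in increasing order of $q$, converges to a positive number.

\begin{Thm}[Heath-Brown--Moroz]\label{hbm}
Let $G$ be an irreducible integral binary cubic form with $G(1,1)>0$,
and let $x_1,z_1$ be integers such that the polynomial
$G(x_1+Mi,z_1+Mj)$ in $i,j$ has no fixed prime divisor. Let $\nu(q)$ be
the number of its zeros modulo $q$. There is a $c_0>0$ such that, with
$$I(X)=\big(X,\ X+X(\log X)^{-c_0}\big],$$
the number of integer points $(i,j)\in I(X)^2$ at which the polynomial
is prime is asymptotic, as $X\to\infty$, to
$$\frac{\sigma\,|I(X)|^2}{3\log X},\qquad
\sigma=\prod_q\Big(1-\frac{\nu(q)}{q^2}\Big)\Big(1-\frac1q\Big)^{-1}.$$
\end{Thm}
\begin{proof} This is the asymptotic form of the main theorem of
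\cite{hbm}. \end{proof}

\begin{Cor}\label{many primes}
Let $(x_1,z_1)$ represent an admissible class. For large $X$, every
pair $(x,z)=(x_1+Mi,z_1+Mj)$ with $i,j\in I(X)\cap\Z$ is admissible, and
$|F(x,z)|$ is prime for at least
$$0.333\,\sigma_1|I(X)|^2/\log X$$
of these pairs.
\end{Cor}
\begin{proof}
The ratio $x/z$ tends to $1$, which gives the first claim. Apply the
theorem to $G=\tau F$. We have $\nu(q)=0$ for $q\mid M$, and
$\nu(q)=1+(q-1)\rho(q)$ otherwise. In the latter case
$$1-\frac{\nu(q)}{q^2}=1-\frac{\rho(q)}q+\frac{\rho(q)-1}{q^2}
\ge\Big(1-\frac{\rho(q)}q\Big)\Big(1-\frac1{q^2}\Big)>0.$$
So there is no fixed prime divisor, and $\sigma\ge(1-10^{-4})\sigma_1$.
\end{proof}


\section{Comparing Selmer groups}

We now bound the Selmer group of the twist by $zF(x,z)$, when
$|F(x,z)|$ is prime, in terms of a group whose definition does not
involve that prime. Our references for $2$-Selmer groups of twists are
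\cite{mazur-rubin} and \cite{kmr}.

\subsection{Local conditions}

Fix a root $\theta\in L$ of $f$, and identify $E^d[2]$ with $E[2]$ for
all $d$. For a field $K\supset\Q$, we identify $H^1(K,E[2])$ in the
usual way with the group of square classes in $(L\otimes K)^\times$ of
square norm. The Kummer map of $E^d$ sends a point $(x,y)$ with $y\ne0$
to the class of $d(x-\theta)$. For $d\in\Q_v^\times$ let
$$H_v(d)\subset H^1(\Q_v,E[2])$$
be the image of $E^d(\Q_v)$. It depends only on the square class of $d$.

\begin{Lem}\label{local}
\
\begin{enumerate}
\item $H_v(d)$ is its own orthogonal complement under the local Tate
pairing.
\item Let $q\nmid u$. Then $H_q(d)$ has dimension $0$, $1$ or $2$
according as Frobenius acts on $E[2]$ with order $3$, $2$ or $1$. If
$\ord_q(d)$ is even, $H_q(d)$ is the unramified subgroup, which consists
of the classes represented by units. If $\ord_q(d)$ is odd, $H_q(d)$
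meets the unramified subgroup trivially.
\item If $f$ has one real root then $H^1(\R,E[2])=0$. If it has three,
listed in increasing order, then $H_\infty(1)$ and $H_\infty(-1)$ are
generated by the sign vectors $(+,-,-)$ and $(-,-,+)$, respectively.
\end{enumerate}
\end{Lem}
\begin{proof}
Part (a) is Tate duality, part (b) is in \cite[\S2]{mazur-rubin}, and
part (c) is read off from the formula for the Kummer map.
\end{proof}

\begin{Def}
A \emph{twisted structure} is a family $\sel$ of local conditions
$\sel_v=H_v(d_v)$, with $d_v\in\Q_v^\times$ a unit for almost all $v$.
Its Selmer group $\Sel(\sel)$ consists of the classes in $H^1(\Q,E[2])$
whose localization lies in $\sel_v$ for every $v$.
\end{Def}

If $d_v=D$ for all $v$, then $\Sel(\sel)=\Sel_2(E^D)$. In general the
$d_v$ need not come from a rational number.

\begin{Thm}[Klagsbrun--Mazur--Rubin]\label{parity}
For twisted structures $\sel$ and $\sel'$,
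$$\dim\Sel(\sel)-\dim\Sel(\sel')\equiv
\sum_v\dim\sel_v/(\sel_v\cap\sel'_v)\pmod 2.$$
\end{Thm}
\begin{proof}
By \cite[Lemma 5.2]{kmr} the groups $H_v(d)$ are all Lagrangian for one
global metabolic structure on $E[2]$. Now apply \cite[Theorem 3.9]{kmr}.
\end{proof}

\begin{Cor}\label{sign}
Let $D$ be a squarefree integer which is a square in $\Q_q$ for all
$q\mid u$. Then $\dim\Sel_2(E^D)$ is even if and only if $D$ has sign
$\tau$.
\end{Cor}
\begin{proof}
Compare $E^D$ with $E$. A prime $q\mid D$ makes an odd contribution to
the sum in Theorem \ref{parity} exactly when $\chi(q)=-1$. Since
$\chi(D)=1$, the total contribution of the finite places is odd exactly
when $D<0$ and $\mathrm{disc}(L)<0$. The real place contributes $1$ if
$D<0$ and $\mathrm{disc}(L)>0$, and $0$ otherwise. So the two Selmer
ranks have opposite parity exactly when $D<0$.
\end{proof}

\subsection{The descent}

Let $\cz^+$ be the set of positive integers congruent modulo $M$ to
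$z_0$ times the square of a unit, and let $\cz$ be the set of its
squarefree elements.

\begin{Def}
For $z\in\cz$ and a vector of signs $\epsilon=(\epsilon_q)_{q\mid z}$,
let $\sel(z,\epsilon)$ be the twisted structure given by
$$d_v=\begin{cases}
\tau'&v=\infty,\\
D_0&v\mid M,\\
zt_q&v=q\mid z,\text{ where }t_q\in\Z_q^\times\text{ and }
(\frac{t_q}q)=\epsilon_q,\\
1&\text{otherwise.}\end{cases}$$
Put $s(z,\epsilon)=\dim\Sel(\sel(z,\epsilon))$. For an integer $x$ prime
to $z$, write $\epsilon(x)$ for the vector of Legendre symbols
$(\frac xq)$ with $q\mid z$.
\end{Def}

\begin{Prop}\label{descent}
Let $(x,z)$ be admissible, with $z$ squarefree and $\ell=|F(x,z)|$
prime. Then $D=zF(x,z)$ is squarefree and $P_{x,z}$ has infinite order.
If moreover $s(z,\epsilon(x))=1$, then $\dim\Sel_2(E^D)=2$.
\end{Prop}
\begin{proof}
As $\ell$ is prime, $x$ and $z$ are coprime. From
$F(x,z)\equiv x^3\pmod z$ we see that $\ell\nmid z$, so $D$ is
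squarefree. The Kummer class of $P_{x,z}$ is
$$\kappa=F(x,z)(x-\theta z).$$
The element $x-\theta z$ generates a prime of norm $\ell$, and $\ell$ is
unramified in $L$. So $\kappa$ has valuation one at each of the other
primes of $L$ above $\ell$, and $P_{x,z}\notin2E^D(\Q)$. The torsion
subgroup of $E^D(\Q)$ has odd order, and hence $P_{x,z}$ has infinite
order. By Lemma \ref{admissible} and Corollary \ref{sign},
$\dim\Sel_2(E^D)$ is even and positive. It remains to show that it is at
most $3$ when $s(z,\epsilon(x))=1$.

Let $T=\{\ell\}$ in the noncyclic case and $T=\{\ell,\infty\}$ in the
cyclic case. For $v\notin T$ the group $H_v(D)$ is the local condition
of $\sel(z,\epsilon(x))$. At $v\mid M$ this is Lemma
\ref{admissible}(a), and at $v\mid z$ it follows from
$F(x,z)\equiv x^3\pmod z$. The kernel of the localization map
\begin{equation}\label{localization}
\Sel_2(E^D)\to\bigoplus_{v\in T}H_v(D)
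\end{equation}
is therefore contained in $\Sel(\sel(z,\epsilon(x)))$, and has dimension
at most one. In the noncyclic case $\chi(\ell)=-1$, so the target has
dimension one and the proof is complete.

In the cyclic case the target has dimension three, and we show that
(\ref{localization}) is not surjective. Let
$\kappa'=F(x,z)(x-\theta'z)$ be the image of $\kappa$ under a nontrivial
automorphism of $L$. It has square norm, and so defines a class in
$H^1(\Q,E[2])$. This class is trivial at $q\mid u$ by Lemma
\ref{admissible}(b). It is trivial at $q\mid z$ because
$\kappa'\equiv x^4\pmod{q\co_L}$. At every other prime $q\ne\ell$ it is
unramified. Thus $\kappa'_v\in H_v(D)$ for all $v\notin T$, and global
reciprocity gives
$$\langle a,\kappa'\rangle_\ell+\langle a,\kappa'\rangle_\infty=0
\qquad\text{for all }a\in\Sel_2(E^D).$$
Since $x/z$ lies between two roots of $f$, the sign vector
$\kappa_\infty$ is nontrivial, and so generates $H_\infty(D)$. The
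vector $\kappa'_\infty$ is a nontrivial cyclic permutation of it, and
hence does not lie in $H_\infty(D)=H_\infty(D)^\perp$. The displayed
equation is therefore a nontrivial linear condition on the target of
(\ref{localization}).
\end{proof}

\subsection{Auxiliary primes}

To study $s(z,\epsilon)$ we relate it to a second family of twists,
which has positive density. Choose an integer $m_0$ congruent modulo $M$
to $\tau'F(x_0,z_0)$ times the square of a unit. In the noncyclic case
$\chi(m_0)=\chi(\tau c)=-1$. In the cyclic case we choose the square so
that the cubic characters of $L$ are nontrivial at $m_0$. Let $\cp$ be
the set of primes $m\equiv m_0\pmod M$. The Frobenius of $m\in\cp$ acts
on $E[2]$ with order $2$ in the noncyclic case, and with order $3$ in
the cyclic case.

Put $k=L$ in the noncyclic case and $k=\Q$ in the cyclic case. Each
$m\in\cp$ is the norm of exactly one prime $\gm$ of $k$. For
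$a\in k^\times$ let $\psi_a$ be the Hecke character attached to
$k(\sqrt a)/k$.

Let $\cn$ be the set of positive squarefree integers congruent modulo
$M$ to $z_0m_0$ times the square of a unit. For $n\in\cn$, the quotient
$\tau'n/D_0$ is a square in $\Q_q$ for all $q\mid M$. Define
$$\phi(n)=\begin{cases}
2&\text{in the noncyclic case, if }\Sel_2(E^{\tau'n})=0,\\
1&\text{in the cyclic case, if }\dim\Sel_2(E^{\tau'n})=1,\\
0&\text{otherwise.}\end{cases}$$

\begin{Lem}\label{one prime}
Let $z\in\cz$ and $m\in\cp$ with $m\nmid z$, and put
$\epsilon=\epsilon(\tau'm)$. If $s(z,\epsilon)\ne1$ then $\phi(zm)=0$.
If $s(z,\epsilon)=1$ and $a$ generates $\Sel(\sel(z,\epsilon))$, then
$$\phi(zm)=\begin{cases}1-\psi_a(\gm)&\text{in the noncyclic case,}\\
1&\text{in the cyclic case.}\end{cases}$$
\end{Lem}
\begin{proof}
The local conditions of $E^{\tau'zm}$ and $\sel(z,\epsilon)$ agree away
from $m$. In the cyclic case both are zero at $m$, and the lemma follows.

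In the noncyclic case they are distinct lines at $m$. The classes
trivial at $m$ form a common subgroup of the two Selmer groups, of
codimension at most one in each. By Theorem \ref{parity} the two
dimensions have opposite parity. Hence $\Sel_2(E^{\tau'zm})=0$ if and
only if $s(z,\epsilon)=1$ and $a$ is nontrivial at $m$.

The algebra $L\otimes\Q_m$ is the product of $L_\gm=\Q_m$ and the
unramified quadratic extension of $\Q_m$. The class $a$ is represented
there by a pair of units $(a_1,a_2)$ with $a_1\N(a_2)$ a square. The unit
$a_2$ is a square if and only if its norm is. So $a$ is trivial at $m$
exactly when $a_1$ is a square, that is, when $\psi_a(\gm)=1$.
\end{proof}


\section{Distribution of Selmer ranks}

For $z\in\cz$ let
$$g(z)=2^{-\omega(z)}\,\#\{\epsilon\mid s(z,\epsilon)=1\}.$$
The aim of this section is to show that, at suitable scales, $g$ has
average greater than $5/6$.

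\subsection{Smith's theorem}

Set $\alpha=\prod_{j\ge1}(1-2^{-2j-1})$. Since
$\sum_{j\ge3}2^{-2j-1}=1/96$,
\begin{equation}\label{alpha}
\alpha\ge\frac78\cdot\frac{31}{32}\cdot\frac{95}{96}>0.8388.
\end{equation}

\begin{Thm}[Smith]\label{smith}
Consider the squarefree integers $d$ prime to $M$ with prescribed sign
and prescribed square class in $\Q_q$ for each $q\mid M$, ordered by
$|d|$. The parity of $\dim\Sel_2(E^d)$ is constant on this set. If it is
even, the $d$ with $\Sel_2(E^d)=0$ have relative density $\alpha/2$. If
it is odd, the $d$ with $\dim\Sel_2(E^d)=1$ have relative density
$\alpha$.
\end{Thm}
\begin{proof}
This is \cite[Theorem 2.14]{smith}, in the parity-invariant alternating
case. Its hypotheses are verified for curves over $\Q$ with irreducible
$E[2]$ in Examples 3.2 and 3.3 there. As $E[2]$ is irreducible, every
twist is favored in the sense of that paper.
\end{proof}

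By Corollary \ref{sign}, the twists by $\tau'n$ with $n\in\cn$ have even
Selmer rank in the noncyclic case and odd Selmer rank in the cyclic
case. In both cases we obtain
\begin{equation}\label{mean}
\sum_{n\in\cn,\ n\le N}(\phi(n)-\alpha)=o(N).
\end{equation}

\subsection{Characters at the auxiliary primes}

For a quadratic Hecke character $\psi$ of $k$, put
$$T(\psi,Y)=\sum_{m\in\cp,\ m\le Y}\psi(\gm).$$
Call $\psi$ \emph{degenerate} if $\psi=\xi\circ\N$ for a Dirichlet
character $\xi$ modulo $M$. The next lemma is a large sieve argument in
the style of Linnik.

\begin{Lem}\label{regular}
Fix $0<\gamma<1$. For each large $N$ there is a set
$\mathcal E\subset\{1,\dots,N\}$, with
$\sum_{z\in\mathcal E}1/z=o(\log N)$, such that every $z\le N$ outside
$\mathcal E$ has the following properties.
\begin{enumerate}
\item $2^{\omega(z)}\le(\log N)^2$.
\item If $\psi$ is a nondegenerate quadratic character of $k$,
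unramified at the finite primes not dividing $Mz$, then
$|T(\psi,Y)|\le Y(\log N)^{-4}$ for $N^\gamma\le Y\le N$.
\end{enumerate}
\end{Lem}
\begin{proof}
In this proof implied constants may depend on $\gamma$. The integers
violating (a) have bounded reciprocal sum, because
$\sum_{z\le N}2^{\omega(z)}/z\ll(\log N)^2$.

Let $\Psi$ be the set of quadratic characters of $k$ whose conductor has
norm at most $N^4$. It has $O(N^8)$ elements. It contains the characters
in (b), whose conductors have norm $O(z^3)$. Call $\psi\in\Psi$
\emph{exceptional} if it is nondegenerate and violates the inequality in
(b) for some $Y$.

We first count exceptional characters. Fix $Y\in[N^\gamma,N]$, and let
$\psi_1,\dots,\psi_R$ be the members of $\Psi$ with
$|T(\psi_i,Y)|\ge\frac12Y(\log N)^{-4}$. For $h=\lceil32/\gamma\rceil$,
expand
$$T(\psi,Y)^h=\sum_{\N\ga\le Y^h}c_\ga\psi(\ga),\qquad 0\le c_\ga\le h!.$$
Bombieri's form of Bessel's inequality \cite[Chapter 1]{montgomery} gives
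$$\sum_i|T(\psi_i,Y)|^{2h}\le\Big(\sum_\ga c_\ga^2\Big)
\max_i\sum_j\Big|\sum_{\N\ga\le Y^h}\psi_i(\ga)\psi_j(\ga)\Big|.$$
For $i\ne j$, the product $\psi_i\psi_j$ is a nonprincipal character to
a modulus of norm at most $N^8$. As $[k:\Q]\le3$, Landau's extension of
the P\'olya--Vinogradov inequality \cite{landau} bounds the inner sum by
$O(N^8Y^{h/2})$. The right hand side is thus
$$\ll Y^h\big(Y^h+N^{16}Y^{h/2}\big)\ll Y^{2h},$$
and $R\ll(\log N)^{8h}$.

Now let $Y$ run through a geometric progression which starts at
$N^\gamma$ and has ratio $1+\frac14(\log N)^{-4}$. Since
$|T(\psi,Y)-T(\psi,Y')|\le|Y-Y'|+1$, every exceptional character is
counted at one of these $O((\log N)^5)$ values. Hence there are
$O((\log N)^{8h+5})$ exceptional characters.

The Siegel--Walfisz theorem for $k$ \cite{mitsui} states that, for any
$A>0$, a nontrivial ray class character whose conductor has norm at most
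$(\log Y)^A$ has sum $O_A(Y(\log Y)^{-A})$ over the primes of norm at
most $Y$. Up to an error $O(Y^{1/2})$, the sum $T(\psi,Y)$ is a linear
combination of such sums for the characters $\psi\cdot(\xi\circ\N)$, with
$\xi$ modulo $M$. These are nontrivial if $\psi$ is nondegenerate. So
for large $N$ the conductor of every exceptional character has norm
greater than any prescribed power of $\log N$.

Let $n(\psi)$ be the product of the primes $q\nmid M$ above which $\psi$
ramifies. The conductor of $\psi$ has norm $O(n(\psi)^3)$, so
$n(\psi)\ge(\log N)^{8h+6}$ for exceptional $\psi$. An integer $z$
violating (b) is divisible by one of these $n(\psi)$. The reciprocal sum
of all such $z\le N$ is therefore bounded.
\end{proof}

\subsection{Removing the auxiliary prime}

\begin{Prop}\label{density}
Let $\eta>0$. If $\beta>0$ is small enough, then for every large $N$
there is a $Z\in[N^{1-\beta},N]$ with
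$$\sum_{z\in\cz,\ z\le Z}(g(z)-\alpha)\ge-\eta Z.$$
\end{Prop}
\begin{proof}
Fix $\beta<1/4$. Let $\cp_N=\cp\cap(N^{\beta^2},N^\beta]$, and let
$\omega_N(n)$ be the number of primes of $\cp_N$ dividing $n$. As
$N\to\infty$,
$$\lambda:=\sum_{m\in\cp_N}\frac1m\longrightarrow
\frac{\log(1/\beta)}{\#(\Z/M\Z)^\times}.$$
Tur\'an's inequality $\sum_{n\le N}(\omega_N(n)-\lambda)^2\ll\lambda N$,
together with (\ref{mean}) and the Cauchy--Schwarz inequality, shows
that for large $N$
\begin{equation}\label{turan}
\sum_{m\in\cp_N}\ \sum_{\substack{z\in\cz,\ m\nmid z\\ z\le N/m}}
(\phi(zm)-\alpha)
=\sum_{\substack{n\in\cn\\ n\le N}}\omega_N(n)(\phi(n)-\alpha)
\ll\lambda^{1/2}N.
\end{equation}
The implied constant here does not depend on $\beta$.

We claim that $\phi(zm)$ may be replaced by $g(z)$ on the left, with an
error $o(N)$. In proving this we allow constants to depend on $\beta$.
Take $\mathcal E$ from Lemma \ref{regular} with $\gamma=\beta^2$. A
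given $z$ occurs with $O(N/(z\log N))$ primes $m$, so the terms with
$z\in\mathcal E$ contribute $o(N)$.

Fix $z\in\cz$ outside $\mathcal E$. For $m\nmid z$, the indicator
function of the condition $\epsilon(\tau'm)=\epsilon$ is
$$2^{-\omega(z)}\sum_{d\mid z}\leg{\tau'm}{d}\prod_{q\mid d}\epsilon_q.$$
Here $(\frac md)=\psi_{d^*}(\gm)$, where $d^*=\pm d\equiv1\pmod4$. Insert
this in Lemma \ref{one prime} and sum over the $\epsilon$ with
$s(z,\epsilon)=1$. We find that $\phi(zm)-g(z)$ is a linear combination
of the values at $\gm$ of the characters
\begin{itemize}
\item $\psi_{d^*}$, with $d\mid z$ and $d>1$,
\item in the noncyclic case, $\psi_{ad^*}$, with $d\mid z$ and $a$ a
nontrivial class in one of the groups $\Sel(\sel(z,\epsilon))$.
\end{itemize}
The coefficients do not depend on $m$, and the sum of their absolute
values is at most $2^{\omega(z)+1}$.

These characters are unramified at the finite primes not dividing $Mz$.
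They are also nondegenerate. This is clear when $k=\Q$. When $k=L$ we
have $L\cap\Q(\mu_M)=\Q$, so if $\psi_{ad^*}$ is degenerate (with $a=1$
allowed), then $ad^*$ has the same square class in $L$ as a rational
number $b$ with $\sqrt b\in\Q(\mu_M)$. Since $\N(a)$ is a square, taking
norms shows that $d^*/b$ is a rational square. As $d$ is prime to $M$,
this forces $d=1$, and then $a$ is trivial.

Put $Y=\min(N^\beta,N/z)$, which we may assume exceeds $N^{\beta^2}$.
The primes $m\mid z$ number $O(\log N)$, so Lemma \ref{regular} gives
$$\sum_{m\in\cp_N,\ m\le Y,\ m\nmid z}(\phi(zm)-g(z))
\ll\frac{2^{\omega(z)}Y}{(\log N)^4}\ll\frac N{z(\log N)^2}.$$
Summing over $z\le N$ proves the claim.

The pairs $(z,m)$ with $m\mid z$ and $zm\le N$ number at most
$\sum_{m\in\cp_N}N/m^2=o(N)$. So (\ref{turan}) implies
$$\sum_{m\in\cp_N}\ \sum_{z\in\cz,\ z\le N/m}(g(z)-\alpha)
\ge-C\lambda^{1/2}N=-C\lambda^{-1/2}\sum_{m\in\cp_N}\frac Nm$$
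for large $N$, with $C$ independent of $\beta$. If $\beta$ is small then
$C\lambda^{-1/2}\le\eta$, and we may take $Z=N/m$ for some $m\in\cp_N$.
\end{proof}

For the sieve we need this result with a weight, and on a short
interval. For $z\in\cz^+$ define
$$b(z)=\begin{cases}1-g(z)&z\in\cz,\\1&z\notin\cz,\end{cases}
\qquad\quad w(z)=\prod_{q\mid z}\Big(1-\frac3q\Big)^{-1}.$$

\begin{Cor}\label{box}
If $\beta>0$ is small enough, then for every large $N$ there are an
$X\in[N^{1-2\beta},N]$ and a representative $(x_1,z_1)\in[1,M]^2$ of an
admissible class such that
$$\sum_{j\in I(X)\cap\Z}b(z_1+Mj)\,w(z_1+Mj)\le0.165\,|I(X)|.$$
Here $I(X)$ is the interval attached to $(x_1,z_1)$ in Corollary
\ref{many primes}.
\end{Cor}
\begin{proof}
Let $\mu$ be the density of $\cz^+$, and take $Z$ from Proposition
\ref{density} with $\eta=0.002\mu$. Every prime dividing an element of
$\cz^+$ exceeds $10^4$. So the relative density of $\cz^+\setminus\cz$
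in $\cz^+$ is less than $10^{-4}$. Writing $w(z)$ as the sum of
$\prod_{q\mid d}3/(q-3)$ over the squarefree divisors $d$ of $z$, we see
that the mean value of $w-1$ on $\cz^+$ is
$$\prod_{q\nmid M}\Big(1+\frac3{q(q-3)}\Big)-1<4\cdot10^{-4}.$$
Now $bw\le b+(w-1)$, and $1-\alpha<0.1612$ by (\ref{alpha}). For large
$N$ it follows that
$$\sum_{z\in\cz^+,\ z\le Z}b(z)w(z)\le0.164\,\mu Z.$$
Some residue class $z_1\equiv t^2z_0\pmod M$ contributes at most
$0.164\,Z/M$ to this sum. Take $x_1\equiv t^2x_0\pmod M$.

Starting at $X=Z^{1-\beta}$, place intervals $I(X)$ end to end for as
long as they remain below $Z/M-1$. Their total length is asymptotic to
$Z/M$. Since $bw\ge0$, one of them satisfies the stated inequality.
\end{proof}


\section{The sieve}\label{sieve section}

Fix a representative $(x_1,z_1)\in[1,M]^2$ of an admissible class. Let
$X$ be large, and put
$$I=I(X),\qquad \mathcal X=\{x_1+Mi\mid i\in I\cap\Z\},\qquad
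R=X^{199/200}.$$
In Sections \ref{sums} and \ref{upper} we also fix $z=z_1+Mj$ with
$j\in I\cap\Z$. All estimates are uniform in $z$.

\subsection{Character sums}\label{sums}

We must follow the symbols $(\frac xd)$, for $d\mid z$, along
progressions with as few as $X^{1/200-o(1)}$ terms. This is too short
for Burgess's bound, since $d$ may be as large as $z$. The saving comes
from averaging over the progressions. Write $\sum^\flat_n$ for a sum
over squarefree $n$ prime to $Mz$.

\begin{Lem}\label{burgess}
There is an absolute constant $\delta_0>0$ such that, for every
squarefree divisor $d>1$ of $z$,
$$\sideset{}{^\flat}\sum_{n\le R}\
\sum_{\substack{\nu\bmod n\\ f(\nu)\equiv0}}\
\Bigg|\sum_{\substack{x\in\mathcal X\\ x\equiv\nu z\ (\mathrm{mod}\ n)}}
\leg xd\Bigg|\ll X^{1-\delta_0}.$$
\end{Lem}
\begin{proof}
It suffices to bound the part $S$ of the sum with $Q\le n<2Q$, where
$1\le Q\le R$. Put $K=X/Q\ge X^{1/200}$. There are at most $QX^{o(1)}$
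pairs $(n,\nu)$ in this range. Each inner sum runs over an arithmetic
progression whose difference $Mn$ is prime to $d$. If $d\le K$, the
P\'olya--Vinogradov inequality gives
$$S\ll QK^{1/2}X^{o(1)}=X^{1+o(1)}K^{-1/2}.$$
So we may assume that $d>K$.

Let $e=400$ and $h=\lfloor X^{1/e}\rfloor$. For $a$ modulo $d$ set
$$W(a)=\Big|\sum_{i=1}^h\leg{a+i}d\Big|.$$
Let $A(a)$ be the number of pairs $(n,x)$, with $n$ in our range and
$x\in\mathcal X$, such that
$$n\mid F(x,z),\qquad x\equiv aMn\pmod d.$$
Replacing $x$ by $x+iMn$ with $1\le i\le h$ changes an inner sum by
$O(h)$. Averaging over $i$ gives
\begin{equation}\label{shift}
S\le\frac1h\sum_{a\bmod d}A(a)W(a)+O\big(hQX^{o(1)}\big).
\end{equation}
The error term is $O(X^{1-1/400+o(1)})$. The divisor bound shows that
\begin{equation}\label{total}
\sum_aA(a)\ll X^{1+o(1)}.
\end{equation}

Next we bound each $A(a)$. Put $B=(d/K)^{1/2}>1$. By Dirichlet's
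approximation theorem there are integers $b_1,b_2$ with
$$1\le b_1\le B,\qquad |b_2|\le d/B,\qquad b_1aM\equiv b_2\pmod d.$$
For a pair $(n,x)$ counted by $A(a)$ we have $b_1x-b_2n=dt$ for an
integer $t$ with
$$|t|\ll BX/d+Q/B\ll X(dK)^{-1/2}.$$
The last quantity is $\gg1$, because $d\ll X$ and $K\le X$. Reducing
modulo $n$ gives
$$F(dt,b_1z)\equiv b_1^3F(x,z)\equiv0\pmod n.$$
The integer $F(dt,b_1z)$ has size $X^{O(1)}$, and is nonzero because $f$
has no rational root. Each $t$ therefore allows only $X^{o(1)}$ values
of $n$, and $t$ and $n$ together determine $x$. Hence
\begin{equation}\label{multiplicity}
A(a)\ll X^{1+o(1)}(dK)^{-1/2}.
\end{equation}

As $d$ is squarefree, Burgess's moment estimate \cite{burgess}, a
consequence of Weil's bound for complete character sums, gives
\begin{equation}\label{moment}
\sum_{a\bmod d}W(a)^{2e}\ll X^{o(1)}\big(dh^e+d^{1/2}h^{2e}\big)
\ll X^{o(1)}d^{1/2}h^{2e}.
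\end{equation}
The second inequality holds because $h^e\gg X\gg d$. By H\"older's
inequality and (\ref{total})--(\ref{moment}),
$$\sum_aA(a)W(a)\le\Big(\sum_aA(a)\Big)^{1-\frac1{2e}}
\Big(\max_aA(a)\sum_aW(a)^{2e}\Big)^{\frac1{2e}}
\ll hX^{1+o(1)}K^{-\frac1{4e}}.$$
Substituting this in (\ref{shift}) proves the lemma.
\end{proof}

\subsection{Bounding the bad pairs}\label{upper}

Say that $x\in\mathcal X$ is \emph{bad for $z$} if $|F(x,z)|$ is prime,
and either $z$ is not squarefree or $s(z,\epsilon(x))\ne1$.

\begin{Prop}\label{bad}
For some absolute $\delta_1>0$, the number of $x\in\mathcal X$ which are
bad for $z$ is at most
$$(2\sigma_1+o(1))\,\frac{b(z)w(z)|I|}{\log R}+O(X^{1-\delta_1}).$$
\end{Prop}
\begin{proof}
If $z$ is not squarefree, put $\Phi(x)=1$. Otherwise put
$$\Phi(x)=\sum_{\epsilon:\ s(z,\epsilon)\ne1}\ \prod_{q\mid z}
\frac12\Big(1+\epsilon_q\leg xq\Big)
=b(z)+\sum_{d\mid z,\ d>1}c_d\leg xd,$$
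where $|c_d|\le1$. In both cases $\Phi\ge0$, and $\Phi(x)=1$ when $x$ is
bad. For squarefree $n$ prime to $Mz$, define $r_n$ by
$$\sum_{x\in\mathcal X,\ n\mid F(x,z)}\Phi(x)
=\frac{\rho(n)}n\,b(z)|I|+r_n.$$
The condition $n\mid F(x,z)$ says that $x\equiv\nu z\pmod n$ for a root
$\nu$ of $f$ modulo $n$. The constant term of $\Phi$ contributes
$O(\rho(n))$ to $r_n$. The other terms number $X^{o(1)}$, and Lemma
\ref{burgess} applies to each. Hence
$\sum^\flat_{n\le R}|r_n|\ll X^{1-\delta_1}$ for some $\delta_1>0$.

We sift the values $F(x,z)$, with weights $\Phi(x)$, by the primes
$q<R^{1/2}$ not dividing $Mz$. The prime values have size $\asymp X^3$,
and so survive. By the prime ideal theorem,
$$\prod_{y_1\le q<y_2,\ q\nmid Mz}\Big(1-\frac{\rho(q)}q\Big)^{-1}
\le\frac{\log y_2}{\log y_1}\Big(1+O\Big(\frac1{\log y_1}\Big)\Big)$$
for $2\le y_1<y_2$. This is uniform in $z$, since omitting primes only
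decreases the product. We may therefore apply the linear sieve
\cite[Theorem 1]{iwaniec} with level $R$. Its upper bound function takes
the value $\exp(\gamma_0)$ at $2$, where $\gamma_0$ is Euler's constant.
The number of bad $x$ is thus at most
$$(\exp(\gamma_0)+o(1))\,b(z)|I|
\prod_{q<R^{1/2},\ q\nmid Mz}\Big(1-\frac{\rho(q)}q\Big)
+O(X^{1-\delta_1}).$$
Since $\rho(q)\le3$, the product is at most
$$w(z)\prod_{q<R^{1/2},\ q\nmid M}\Big(1-\frac{\rho(q)}q\Big)
=w(z)\,\frac{2\sigma_1\exp(-\gamma_0)+o(1)}{\log R},$$
by Mertens's theorem and the definition of $\sigma_1$.
\end{proof}

\subsection{Twists of rank two}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\beta>0$ be small and $N$ large, and take $X$ and $(x_1,z_1)$ from
Corollary \ref{box}. Consider the pairs $(x,z)=(x_1+Mi,z_1+Mj)$ with
$i,j\in I\cap\Z$. Summing Proposition \ref{bad} over $z$, we find that
the number of pairs in which $x$ is bad for $z$ is at most
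$$\Big(2\cdot0.165\cdot\frac{200}{199}+o(1)\Big)
\frac{\sigma_1|I|^2}{\log X}<0.332\,\frac{\sigma_1|I|^2}{\log X}.$$
Comparing with Corollary \ref{many primes}, we are left with at least
$0.001\,\sigma_1|I|^2/\log X$ admissible pairs for which $|F(x,z)|$ is
prime, $z$ is squarefree, and $s(z,\epsilon(x))=1$.

For each of them put $D=zF(x,z)$. By Lemma \ref{admissible}(a), $D$ is a
square in $\Q_q$ for $q\in\Sigma$. By Proposition \ref{descent}, $D$ is
squarefree, $E^D(\Q)$ is infinite, and $\dim\Sel_2(E^D)=2$.

The Cassels pairing is alternating \cite{cassels}, so
$$\Sel_{2^\infty}(E^D)\cong(\Q_2/\Z_2)^\varrho\oplus G\oplus G$$
for an integer $\varrho$ and a finite group $G$. The $2$-torsion
subgroup is $\Sel_2(E^D)$, because $E^D(\Q)[2]=0$. Thus
$\varrho+2\dim G[2]=2$. The point of infinite order gives $\varrho\ge1$,
and so $\varrho=2$ and $G=0$.

It remains to count the values of $D$. The prime $|F(x,z)|\asymp X^3$
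is the largest prime factor of $D$. So $D$ determines $z$ and $F(x,z)$,
and arises from at most three pairs. We have therefore found at least
$X^{2-o(1)}\ge N^{2-4\beta-o(1)}$ values of $D$. All of them satisfy
$|D|\le C_1N^4$ for a constant $C_1$. Take
$N=\lfloor(H/C_1)^{1/4}\rfloor$ and $\beta<\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Consider the exact sequence
$$0\to E^D(\Q)\otimes\Q_2/\Z_2\to\Sel_{2^\infty}(E^D)
\to\Sha(E^D)[2^\infty]\to0.$$
By Theorem \ref{A} the middle term is $(\Q_2/\Z_2)^2$, so the last term
is divisible. It is finite by \cite{openai}, and hence zero. Therefore
$E^D(\Q)$ has rank two.
\end{proof}


\begin{thebibliography}{99}

\bibitem{achenjang-woo} N.~Achenjang and K.~Woo, \emph{Prime values of
linear forms and a quadratic form: one proof and two arithmetic
applications}, arXiv:2611.16062.

\bibitem{burgess} D.~A. Burgess, \emph{On character sums and
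$L$-series}, Proc. London Math. Soc. (3) \textbf{12} (1962), 193--206.

\bibitem{byeon-jeong} D.~Byeon and K.~Jeong, \emph{Infinitely many
elliptic curves of rank exactly two}, Proc. Japan Acad. Ser. A
\textbf{92} (2016), 64--66.

\bibitem{cassels} J.~W.~S. Cassels, \emph{Arithmetic on curves of genus
1. IV. Proof of the Hauptvermutung}, J. Reine Angew. Math. \textbf{211}
(1962), 95--112.

\bibitem{gehrunger} T.~Gehrunger, \emph{The parity conjecture for
semistable genus-2 Jacobians}, arXiv:2612.48326.

\bibitem{gouvea-mazur} F.~Gouv\^ea and B.~Mazur, \emph{The square-free
sieve and the rank of elliptic curves}, J. Amer. Math. Soc. \textbf{4}
(1991), 1--23.

\bibitem{heath-brown} D.~R. Heath-Brown, \emph{Primes represented by
$x^3+2y^3$}, Acta Math. \textbf{186} (2001), 1--84.

\bibitem{hbm} D.~R. Heath-Brown and B.~Z. Moroz, \emph{On the
representation of primes by cubic polynomials in two variables}, Proc.
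London Math. Soc. (3) \textbf{88} (2004), 289--312.

\bibitem{iwaniec} H.~Iwaniec, \emph{Rosser's sieve}, Acta Arith.
\textbf{36} (1980), 171--202.

\bibitem{kmr} Z.~Klagsbrun, B.~Mazur and K.~Rubin, \emph{Disparity in
Selmer ranks of quadratic twists of elliptic curves}, Ann. of Math. (2)
\textbf{178} (2013), 287--320.

\bibitem{kmr-markov} Z.~Klagsbrun, B.~Mazur and K.~Rubin, \emph{A Markov
model for Selmer ranks in families of twists}, Compos. Math.
\textbf{150} (2014), 1077--1106.

\bibitem{koymans-pagano} P.~Koymans and C.~Pagano, \emph{Elliptic curves
of rank one over every number field}, preprint, 2025.

\bibitem{landau} E.~Landau, \emph{Verallgemeinerung eines P\'olyaschen
Satzes auf algebraische Zahlk\"orper}, Nachr. Ges. Wiss. G\"ottingen
(1918), 478--488.

\bibitem{mazur-rubin} B.~Mazur and K.~Rubin, \emph{Ranks of twists of
elliptic curves and Hilbert's tenth problem}, Invent. Math. \textbf{181}
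(2010), 541--575.

\bibitem{mitsui} T.~Mitsui, \emph{Generalized prime number theorem},
Jap. J. Math. \textbf{26} (1956), 1--42.

\bibitem{montgomery} H.~L. Montgomery, \emph{Topics in multiplicative
number theory}, Lecture Notes in Math. 227, Springer, 1971.

\bibitem{openai} OpenAI, preprint on the finiteness of Tate--Shafarevich
groups, 2026, Theorem 1.1; reference 22 of \cite{gehrunger}.

\bibitem{smith} A.~Smith, \emph{The distribution of
$\ell^\infty$-Selmer groups in degree $\ell$ twist families II},
arXiv:2207.05143.

\bibitem{stewart-top} C.~L. Stewart and J.~Top, \emph{On ranks of twists
of elliptic curves and power-free values of binary forms}, J. Amer.
Math. Soc. \textbf{8} (1995), 943--973.

\bibitem{zywina} D.~Zywina, \emph{There are infinitely many elliptic
curves over the rationals of rank 2}, preprint, 2025.

\end{thebibliography}

\end{document}
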